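\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Tangent flows at cylinders over quadratic cones]{Uniqueness of tangent flows for Brakke flows at cylinders over quadratic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
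Let $C_{p,q}$ be an area-minimizing quadratic cone and let $m\ge0$. We prove that if an integral Brakke flow of hypersurfaces has $C_{p,q}\times\R^m$ as a multiplicity one tangent flow at a point, then it has no other tangent flow there. No curvature bound, symmetry or approximation by smooth flows is assumed. The result covers all cylinders over the Simons cone, which carry Jacobi fields of degree one that do not come from rotations. It follows from an $\eps$-regularity theorem with a rate of convergence valid up to the end-time. For static flows it gives the uniqueness of the tangent cones $C_{p,q}\times\R^m$, for every $m$, among all stationary integral varifolds.
\end{abstract}

\maketitle

\section{Introduction}

The mean curvature flow (MCF) of hypersurfaces develops singularities, and the varifold solutions of Brakke \cite{Brakke} allow one to study the flow at and after them. By Huisken's monotonicity formula \cite{Huisken}, the parabolic blow-ups of a Brakke flow at a point converge along subsequences to self-similar flows, called tangent flows. A priori the limit may depend on the subsequence. When one tangent flow is a multiplicity one plane, the end-time regularity theorem of Stuvard and Tonegawa \cite{ST} shows that the flow is smooth up to that time. In \cite{ST2} the same authors take up the next question, whether the occurrence of a singular stationary cone as a tangent flow implies its uniqueness. They answer it for triple junctions, under a structural assumption on the flow.

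In the present paper we answer this question for the standard family of curved singular cones. For $p,q\ge1$, the quadratic cone
\[
C_{p,q}:=\{(x',x'')\in\R^{p+1}\times\R^{q+1}:q|x'|^2=p|x''|^2\}
\]
is minimal. It is area-minimizing exactly when
\begin{equation}\label{pq}
p+q\ge7,\qquad\text{or}\qquad p+q=6\ \text{ and }\ p,q\ge2,
\end{equation}
see \cite{BDG,Lawson,Simoes,Davini}. The cone $C_{3,3}$ is the Simons cone. We fix $p,q$ as in \eqref{pq} and an integer $m\ge0$, and we set
\[
d:=p+q+1,\qquad k:=d+m,\qquad \bC:=C_{p,q}\times\R^m\subset\R^{k+1}.
\]
We write $|\bC|$ for the multiplicity one varifold of $\bC$. We call the case $d=7$, $m\ge1$ \emph{resonant}. For $a>0$ we put $\omega_a(r):=|\log r|^{-a}$ in the resonant case and $\omega_a(r):=r^a$ otherwise. An illustrative form of the main result is the following.

\begin{theorem}\label{main1}
Let $\{V_t\}_{t\in(-T,0]}$ be a $k$-dimensional integral Brakke flow in a neighborhood of $0\in\R^{k+1}$. Suppose that one tangent flow at $(0,0)$ equals $|\bC|$ for $t<0$. Then every tangent flow at $(0,0)$ equals $|\bC|$ for $t<0$. Moreover, there are $a,c>0$ such that, for all small $r$,
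\[
\dist(z,\bC)\le c\,r\,\omega_a(r)\qquad\text{for all }t\in[-r^2,0]\text{ and }z\in\spt\|V_t\|\cap B_r.
\]
\end{theorem}

The restriction to $t<0$ is needed because a Brakke flow may vanish suddenly. Nothing is assumed about the flow near the spine $\{0\}\times\R^m$. It may be smooth there, as in the singularities constructed by Vel\'azquez \cite{Vel}, or singular along all or part of the spine. We record two consequences. The first concerns flows which do not depend on time.

\begin{corollary}\label{cor1}
If a stationary integral $k$-varifold in an open subset of $\R^{k+1}$ has $|\bC|$ as a tangent cone at a point, then this is its only tangent cone there, and the rate of Theorem \ref{main1} holds.
\end{corollary}

The second describes the nearby points at which the Gaussian density $\Theta$ is at least the density $\Theta_\bC$ of $\bC$.

\begin{corollary}\label{cor2}
In the setting of Theorem \ref{main1} there is $r>0$ with the following property. At each point of $Z:=\{X\in B_r\times[-r^2,0]:\Theta(X)\ge\Theta_\bC\}$ the tangent flow is unique for $t<0$, and it is a rotation of $|\bC|$. The set $Z$ lies in the graph of a map $\R^m\times\R\to\R^{d+1}$ which is Lipschitz for the parabolic distance.
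\end{corollary}

We now discuss related works. Uniqueness of tangent flows is known for several classes of smooth shrinkers: compact ones \cite{Schulze}, round cylinders \cite{CM} and asymptotically conical ones \cite{CS}. See also \cite{OAI} for the first singular time of embedded surfaces in $\R^3$. Less is known for singular tangent flows. Besides \cite{ST2}, Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} treat pairs of planes in Lagrangian MCF. Stolarski \cite{Sto} treats cones with smooth link when the mean curvature of the flow is bounded. Ancient flows asymptotic to quadratic cones are studied by Park \cite{Park}. We are not aware of an earlier uniqueness theorem for unrestricted flows at $\bC$, even for $m=0$.

For minimal hypersurfaces, the case $m=0$ of Corollary \ref{cor1} is classical \cite{AA,Simon83}; see \cite{ES} for finer results. For $m=1$, uniqueness was proved by Simon \cite{Simon94} when $d\ge8$. For area-minimizing hypersurfaces with $m=1$, it was proved by Sz\'ekelyhidi \cite{Sz} for $C_{3,3}$ and by Firester, Tsiamis and Wang \cite{FTW} for $C_{2,4}$. We do not use these theorems. Corollary \ref{cor1} appears to be new in the resonant case when $m\ge2$. Our method does not treat general minimal cones, higher multiplicity or forcing terms.

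Next we describe the proof. We measure the distance of the flow from a rotation of $\bC$ at scale $r$ by a weighted height $N(r)$, and we let $F(r)$ be the Gaussian ratio. The theorem follows by summation from two estimates of the form
\begin{equation}\label{scheme}
F(r)-\Theta_\bC\le CN(r)^2,\qquad N(r/L)\le\tfrac12N(r)+K\big(F(Kr)-F(r/L)\big)^{\alpha}.
\end{equation}
Any exponent $\alpha>1/3$ suffices. Away from the spine, the theorem of \cite{ST} represents the flow as a graph near each point of its support, whether or not the flow vanishes just afterwards. Near the spine we use barriers made of Hardt--Simon leaves of slowly varying scale. This idea comes from the elliptic theory \cite{Simon94,Sz,ESz}. Outside the resonant case, a blow-up argument then gives \eqref{scheme} with $\alpha=1/2$.

In the resonant case the blow-up may contain a term $|x|^{-2}P(y)$, where $P$ is an odd cubic polynomial on the spine. For $m=1$, Sz\'ekelyhidi \cite{Sz} discovered that such a term is obstructed at order $N^{4/3}$ by the second coefficient in the expansion of the leaves. He exploited this by constructing model hypersurfaces. The key point of the present paper is that the obstruction can be read off the flow itself. Green's identity forces a certain flux across a tube of radius comparable to $N^{1/3}$ to vanish. A one-sided comparison with the leaves gives the same flux a strict sign. This yields \eqref{scheme} with $\alpha=3/8$. No model is constructed, so the time variable and the dimension of the spine cause no additional difficulty.

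The paper is organized as follows. Section \ref{s2} contains the notation, the $\eps$-regularity theorem, and the deduction of the results above. Section \ref{s3} constructs the barriers. The two estimates in \eqref{scheme} are proved in Sections \ref{s4} and \ref{s5}, and they are combined in Section \ref{s6}. Appendix \ref{app} determines the sign of the second coefficient of the leaves.

\section{Assumptions and main results}\label{s2}

\subsection{Notation}
Points of space are $z=(x,y)\in\R^{d+1}\times\R^m$, and points of space-time are $X=(z,t)$. We set
\[
\vr:=|x|,\qquad \|X\|:=\max\{|z|,|t|^{1/2}\},\qquad \la z\ra:=\max\{1,|z|\}.
\]
The set $\reg\bC:=\bC\cap\{\vr>0\}$ is connected. Let $E_\pm$ be the two components of $\R^{d+1}\setminus C_{p,q}$, and let $\nu$ be the unit normal of $\reg\bC$ pointing into $E_+\times\R^m$. Graphs over $\bC$ are normal graphs. Constants $C$ depend only on $p,q,m$ and on the constants $E_1,\nu_0$ introduced below, unless stated otherwise. When $m=0$, the variable $y$ is to be ignored.

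\subsection{Quadratic cones}\label{s:cones}
The link $\Sigma$ of $C_{p,q}$ is a product of round spheres, and the Jacobi operator of $\bC$ is $J=\Delta+(d-1)\vr^{-2}$. The eigenvalues of $-\Delta_\Sigma-(d-1)$ are
\[
\mu=(d-1)\Big(\frac{i(i+p-1)}p+\frac{j(j+q-1)}q-1\Big),\qquad i,j\ge0 .
\]
To each of them correspond two roots $\gamma^-<\gamma^+$ of $\gamma(\gamma+d-2)=\mu$. They are as follows.
\begin{itemize}
\item For $(i,j)=(0,0)$ the eigenfunction is constant, and $\gamma^+=-\beta$, where
\[
\beta:=\tfrac12\Big(d-2-\sqrt{(d-4)^2-8}\Big)\in(1,2].
\]
We have $\beta=2$ if $d=7$, and $\beta$ is irrational if $d\ge8$. In all cases $2\beta+2<d$.
\item For $(1,0)$ and $(0,1)$ we have $\gamma^+=0$. The eigenfunctions are $e\cdot\nu$ with $e\in\R^{d+1}$.
\item For $(1,1)$ we have $\gamma^+=1$, and the Jacobi fields are generated by rotations of $\R^{d+1}$.
\item For all other pairs $\gamma^+>1$.
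\end{itemize}
For every pair, $\gamma^-<-\beta$.

We use the following facts from Hardt and Simon \cite{HS}; see also \cite{Lin,ES}. Each $E_\pm$ contains a smooth, properly embedded, $O(p+1)\times O(q+1)$-invariant minimal hypersurface $S_\pm$ which meets every ray of $E_\pm$ exactly once, transversally. Since $C_{p,q}$ is strictly minimizing, after a dilation $S_\pm$ is, outside a compact set, the graph of $\pm u_\pm$, where
\[
u_\pm=\vr^{-\beta}(1+o(1))\qquad\text{as }\vr\to\infty.
\]
By elliptic estimates this asymptotic relation may be differentiated. The dilations of $S_\pm$ are called leaves. The next lemma is proved in Appendix \ref{app}. Coefficients of this kind play the same role in \cite{Sz,FTW}.

\begin{lemma}\label{sign}
If $d=7$, then $u_\pm=\vr^{-2}+b_\pm\vr^{-3}+O(\vr^{-5})$, and $b_++b_-<0$.
\end{lemma}

For $x\in E_\pm$ define $\sigma(x)>0$ by $x\in\sigma(x)S_\pm$. Let $\Lambda_\pm:=\sigma^{1+\beta}$ on $E_\pm$ and $\Lambda_\pm:=0$ elsewhere. We also set
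\[
w(z):=\vr^\beta\dist(z,\bC).
\]
These functions are homogeneous of degree $1+\beta$. The sum $\Lambda_++\Lambda_-$ is comparable to $w$, and the ratio of the two tends to $1$ as $\dist(z,\bC)/\vr\to0$. Moreover,
\begin{equation}\label{wprop}
\dist(z,\bC)^{1+\beta}\le w(z)\le|z|^{1+\beta},\qquad|\nabla w|\le C|z|^\beta .
\end{equation}

\subsection{Brakke flows}
An integral Brakke flow is a family of varifolds $V_t$ with locally uniformly bounded mass, with the following properties. For a.e.\ $t$ the varifold $V_t$ is integral and has generalized mean curvature $h$. The field $h$ is locally square integrable in space-time. Finally,
\[
\|V_t\|(\phi)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big((\nabla\phi-\phi h)\cdot h+\phi_t\big)\,d\|V_t\|\,dt
\]
for all $t_1<t_2$ and all $C^1$ functions $\phi\ge0$ with compact spatial support. We write $\cM:=\spt(\|V_t\|\times dt)$. Let
\[
\rho_{X_0}(z,t):=(4\pi(t_0-t))^{-k/2}e^{-|z-z_0|^2/4(t_0-t)},\qquad\rho:=\rho_{(0,0)}.
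\]
We use the following known results. For (B1), (B2) and (B4) see \cite{Brakke,Ilmanen,KT,Ton}.

\smallskip
(B1) \emph{Compactness.} Flows with locally uniform mass bounds converge subsequentially, as measures at each time, to an integral Brakke flow. The Gaussian density is upper semicontinuous under this convergence, and limits of points of $\cM$ lie in the support of the limit. After the initial time we have $\spt\|V_t\|\times\{t\}\subset\cM$ and $\|V_t\|\le\|V_{t-}\|$. Equality holds in the latter for all but countably many $t$.

\smallskip
(B2) \emph{Monotonicity.} Consider a flow in $B_2\times[-4,0]$ with $\|V_t\|(B_r(z))\le E_1r^k$ for all balls in $B_2$. Fix a radial cut-off function $\chi\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_{3/2}$. There is $c_0=c_0(k,E_1)$ such that, for $\|X_0\|\le1$ and $t_0\le0$, the function
\[
F(X_0,r):=\int\chi\,\rho_{X_0}(\cdot,t_0-r^2)\,d\|V_{t_0-r^2}\|+c_0r^2,\qquad0<r\le1,
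\]
is non-decreasing, with $F(X_0,0+)=\Theta(X_0)$. For $F(r):=F((0,0),r)$ and $r_1<r_2$,
\begin{equation}\label{mono}
\int_{-r_2^2}^{-r_1^2}\int_{B_1}\Big|h+\frac{z^\perp}{2|t|}\Big|^2\rho\,d\|V_t\|\,dt\le F(r_2)-F(r_1).
\end{equation}

(B3) \emph{Barrier principle} \cite{Ilmanen,AS,HW}. Let $f$ be smooth near $X\in\cM$, with $\nabla f(X)\ne0$. Suppose that the restriction of $f$ to the points of $\cM$ not later than $X$ has a local maximum at $X$. Then, at $X$,
\[
\Delta f-\nabla^2f(n,n)-f_t\le0,\qquad n:=\nabla f/|\nabla f|.
\]
Comparison with shrinking spheres also gives the following, away from the boundary of the domain. If $(z,t)\in\cM$ and $t'<t$, then there is $(z',t')\in\cM$ with $|z-z'|^2\le2k(t-t')$.

\smallskip
(B4) \emph{Constancy.} If a flow in a ball centered on the spine is supported in $\bC$, then for a.e.\ $t$ we have $V_t=\theta(t)|\bC|$ with $\theta(t)$ a non-negative integer.

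\smallskip
(B5) \emph{End-time regularity} \cite[Theorems 2.2 and 2.3]{ST}. Let $M\ni0$ be a smooth properly embedded hypersurface of $B_1$. Let $V^j$ be integral Brakke flows in $B_1\times[-1,0]$, with uniformly bounded area ratios, which converge to a flow with $\|V_t\|\le\cH^k\lfloor_M$. Suppose that $(z_j,0)\in\cM^j$ and $z_j\to0$. Then there is $r>0$, depending only on $M$ and the area ratios, with the following property. For large $j$, the flow $V^j$ in $B_r\times(-r^2,0)$ is a smooth multiplicity one graph, with uniform estimates on all derivatives up to $t=0$.

This is the theorem of \cite{ST} applied at a scale where $M$ is close to its tangent plane. Its hypotheses are a mass bound below two sheets, small $L^2$-height, and a point of the support at the end-time. All three hold for large $j$.

\subsection{Main result}
Fix $E_1\ge1$ and $\nu_0\in(0,1)$. A $k$-dimensional integral Brakke flow $\{V_t\}_{t\in[-4,0]}$ in $B_2\subset\R^{k+1}$ is called \emph{$\eps$-admissible} if the following hold.
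\begin{itemize}
\item[(A1)] $\|V_t\|(B_r(z))\le E_1r^k$ for all $t$ and all $B_r(z)\subset B_2$.
\item[(A2)] $\|V_{-2}\|(B_1)\le(2-\nu_0)\,\cH^k(\bC\cap B_1)$.
\item[(A3)] $\Theta(0,0)\ge\Theta_\bC$.
\item[(A4)] $\int_{-4}^0\int_{B_2}\dist(z,\bC)^2\,d\|V_t\|\,dt\le\eps^2$.
\end{itemize}
These conditions parallel those of \cite{ST}. Condition (A3) replaces the requirement that the origin lies in the support.

\begin{theorem}\label{main2}
There are positive constants $\eps_1,a,c_1$, depending only on $p,q,m,E_1,\nu_0$, such that every $\eps_1$-admissible flow has the following properties. We have $\Theta(0,0)=\Theta_\bC$. There is $O\in SO(k+1)$ such that every tangent flow at $(0,0)$ equals $|O\bC|$ for $t<0$. Finally,
\begin{equation}\label{rate}
\sup\{\dist(z,O\bC):(z,t)\in\cM,\ \|(z,t)\|\le r\}\le c_1r\,\omega_a(r)\qquad\text{for }0<r\le1/2.
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{main1} and Corollary \ref{cor1}}
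By monotonicity, all small-scale parabolic rescalings of the flow at $(0,0)$ satisfy (A1) with a common $E_1$. Also $\Theta(0,0)=\Theta_\bC$. Along the sequence which converges to $|\bC|$, the rescalings are eventually $\eps_1$-admissible with $\nu_0=1/2$. Theorem \ref{main2} applies, and $O\bC=\bC$ because $|\bC|$ is one of the tangent flows. This proves Theorem \ref{main1}.

A stationary integral varifold is a static Brakke flow, and its tangent flows are its tangent cones. Corollary \ref{cor1} follows. \qed

\subsection{Proof of Corollary \ref{cor2}}
Let $X_j$ and $X_j'$ be distinct points tending to $(0,0)$, with density at least $\Theta_\bC$ and with $t_j'\le t_j\le0$. Choose $r_j\to0$ with $(\|X_j\|+\|X_j'\|)/r_j\to0$. By Theorem \ref{main1}, the rescalings at $X_j$ with scale $r_j$ converge to $|\bC|$ for $t<0$. So Theorem \ref{main2} applies to them for large $j$, which proves the first assertion.

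Passing to the limit in \eqref{rate} shows that the corresponding cones $O_j\bC$ tend to $\bC$. Now rescale at $X_j$ with scale $\|X_j-X_j'\|$. By \eqref{rate}, the limit is supported in $\bC$. By monotonicity and (B4), it equals $|\bC|$ for $t<0$. The images of $X_j'$ subconverge to a point of density at least $\Theta_\bC>1$, which must lie over the spine. Hence $|x_j-x_j'|=o(\|X_j-X_j'\|)$. Thus $Z$ is a Lipschitz graph over a subset of $\R^m\times\R$ when $r$ is small, and the map extends to $\R^m\times\R$. \qed

\section{Barriers near the spine}\label{s3}

In this section $\nu$ denotes the unit normal of the leaves, oriented so that $\zeta:=x\cdot\nu>0$. The symbol $\nabla^T$ denotes the gradient along a leaf, or along its product with $\R^m$. Since $\log\sigma$ is constant on the leaves and $x\cdot\nabla\log\sigma=1$, we have
\[
\nabla\log\sigma=\nu/\zeta,\qquad \partial_\nu\nu=-\nabla^T\log\zeta .
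\]
The asymptotics of $S_\pm$ give $|\nabla\nu|+|\nabla^T\log\zeta|\le C/\vr$, and hence $|\nabla\zeta|\le C$. Consequently, for $e$ tangent to a leaf,
\begin{equation}\label{hess}
|\nabla^2\log\sigma|\le C\zeta^{-2},\qquad\nabla^2\log\sigma\,(\nu,e)=-\zeta^{-2}\partial_e\zeta .
\end{equation}

\begin{lemma}\label{gfun}
There are $c_*>0$ and a smooth function $g$ on $\R^{d+1}\setminus\{0\}$, homogeneous of degree two, such that $\zeta^{-2}\dv_S(\zeta^2\nabla^Tg)\ge c_*$ on every leaf $S$.
\end{lemma}

\begin{proof}
On $S=S_\pm$ we have
\[
\zeta^{-2}\dv_S(\zeta^2\nabla^T|x|^2)=2d+4x\cdot\nabla^T\log\zeta .
\]
This tends to $2d-4\beta>0$ at infinity. Also, the flux of $\zeta^2\nabla^T|x|^2$ through a large orbit of $O(p+1)\times O(q+1)$ is positive. We can therefore choose a smooth invariant function $G>0$ on $S$ which agrees with the expression above outside a large orbit, and such that the integral of $G\zeta^2$ inside that orbit equals this flux.

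The invariant solution of $\dv_S(\zeta^2\nabla^Tg)=G\zeta^2$ is found by integration along the profile curve. It differs from $|x|^2$ by a constant near infinity, and we subtract this constant. The homogeneous extension of $g$ to $E_\pm$ then equals $|x|^2$ near $C_{p,q}\setminus\{0\}$, so the two extensions fit together smoothly. The inequality is invariant under dilations.
\end{proof}

\begin{proposition}\label{tube}
For every $\kappa\in(0,1)$ there is $c>0$ with the following property. Let $s\in(0,1]$, let $\Lambda$ be $\Lambda_+$ or $\Lambda_-$, and consider an integral Brakke flow defined near
\[
Z:=\{\vr\le s,\ |y-y_0|\le1\}\times[t_0,t_1].
\]
Suppose that on $\cM\cap Z$ we have $\Lambda\le M$ everywhere, $\Lambda\le M_0$ where $t=t_0$, and $\Lambda\le M_1$ where $\vr=s$. Then at the points of $\cM\cap Z$ with $y=y_0$,
\[
\Lambda\le(1+\kappa)\big(M_1+M_0e^{-c(t-t_0)/s^2}+Me^{-c/s}\big).
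\]
\end{proposition}

\begin{proof}
We may assume that $\Lambda=\Lambda_+$ and $M_1>0$. Define $\ell(y,t)$ by
\[
e^{(1+\beta)\ell}=M_1+M_0e^{-c(t-t_0)/s^2}+Me^{c(|y-y_0|^2-1)/s}.
\]
Then $s|\nabla\ell|+s^2|\nabla^2\ell|+s^2|\ell_t|\le Cc$ on $Z$. For a small $\kappa_1\ge c$, define on the part of $Z$ where $x\in E_+$
\[
f:=\log\sigma+\psi,\qquad\psi:=\kappa_1s^{-2}g-\ell .
\]
We have $s|\nabla\psi|+s^2|\nabla^2\psi|\le C\kappa_1$ and $\zeta\le s$. Hence $\nabla f\ne0$, and
\[
n=\nabla f/|\nabla f|=\nu+\zeta\nabla^T\psi+O(\zeta^2|\nabla\psi|^2).
\]
The leaves are minimal, so \eqref{hess} gives
\begin{align*}
\Delta\log\sigma-\nabla^2\log\sigma\,(n,n)&=2\nabla^T\log\zeta\cdot\nabla\psi+O(|\nabla\psi|^2),\\
\Delta\psi-\nabla^2\psi(n,n)&=\Delta_{S\times\R^m}\psi+O(\zeta|\nabla\psi||\nabla^2\psi|),
\end{align*}
where $S$ is the leaf through $x$. By Lemma \ref{gfun},
\[
\Delta f-\nabla^2f(n,n)-f_t\ge s^{-2}(c_*\kappa_1-Cc-C\kappa_1^2).
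\]
The right-hand side is positive if we choose first $\kappa_1$ and then $c$ small.

The function $f$ tends to $-\infty$ as $x\to\partial E_+$. By (B3), its maximum on $\cM\cap Z$ is therefore attained where $\vr=s$, $|y-y_0|=1$ or $t=t_0$. At such points $\log\sigma\le\ell$, so $f\le C\kappa_1$. Thus $\log\sigma\le\ell+2C\kappa_1$ on $\cM\cap Z$, and the claim follows if $\kappa_1$ is small depending on $\kappa$.
\end{proof}

\section{Graphical representation and energy estimate}\label{s4}

For an admissible flow, $r\in(0,1]$ and $O\in SO(k+1)$, we define
\begin{equation}\label{defN}
N(r,O):=\max\Big\{r,\ \sup\Big\{\frac{r\,w(O^{-1}z)}{\|X\|^{2+\beta}}:X=(z,t)\in\cM,\ t\le-r^2,\ \|X\|\le1\Big\}\Big\}.
\end{equation}
After the flow is rescaled so that $r$ becomes $1$, this gives $w(O^{-1}z)\le N(r,O)\|X\|^{2+\beta}$ on $\cM\cap\{t\le-1\}$, in the region $\|X\|\le1/r$. By \eqref{wprop}, the quotient in \eqref{defN} is at most $r/\|X\|$. When $O$ is replaced by $O'$, it changes by at most $C\|O-O'\|\,r/\|X\|$.

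\begin{lemma}\label{entropy}
Let $V^j$ be $\eps_j$-admissible with $\eps_j\to0$. Let $\|X_j\|\le1$, $t_j\le0$ and $r_j\to0$. Then $\limsup F_j(X_j,r_j)\le\Theta_\bC$. In particular, any limit of the rescalings at $(0,0)$ with scale $r_j$ is self-similar for $t<0$, with Gaussian ratio $\Theta_\bC$.
\end{lemma}

\begin{proof}
By (A4), a limit $V$ of the $V^j$ is supported in $\bC$ for $t>-4$. By (B4) it has $h=0$, so $\|V_t\|$ is non-increasing. Then (A2) gives $\|V_t\|\le\cH^k\lfloor_\bC$ for $t>-2$. All Gaussian ratios of $\bC$ are at most $\Theta_\bC$. Hence, for fixed $r\in(0,1/2)$,
\[
\limsup F_j(X_j,r_j)\le\limsup F_j(X_j,r)\le\Theta_\bC+c_0r^2.
\]
Let $r\to0$. The last assertion follows from (A3) and \eqref{mono}.
\end{proof}

In the rest of this section and in Section \ref{s5}, we use admissibility only through (A1), (A3) and Lemma \ref{entropy}. These are invariant under rotations. We may therefore rotate the flow and assume that $O=I$.

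\begin{lemma}\label{local}
There are $\eps_2,c\in(0,1)$ with the following property. Let the flow be $\eps_2$-admissible. Let $X_0\in\cM$ satisfy $\|X_0\|\le1/2$ and $0<\vr_0:=\vr(z_0)\le\eps_2^2$. Suppose that
\[
\dist(z,\bC)\le\eps_2\vr_0\qquad\text{on }\cM\cap\big(B_{\vr_0/\eps_2}(z_0)\times[t_0-\vr_0^2/\eps_2^2,\,t_0]\big).
\]
Then in $B_{c\vr_0}(z_0)\times(t_0-c^2\vr_0^2,t_0)$ the flow is the multiplicity one graph of a smooth function $u$ over $\bC$. In the cylinder of half the size,
\[
\vr_0|\nabla u|+\vr_0^2(|\nabla^2u|+|u_t|)\le C\sup|u|.
\]
The function $u$ extends smoothly to $t=t_0$. At that time, in the same ball, $\cM$ is contained in the graph of $u$, and $\|V_{t_0}\|$ is at most its area measure.
\end{lemma}

\begin{proof}
Take a sequence with $\eps_2\to0$, and rescale with scale $\vr_0$ around $((0,y_0),t_0)$. A limit is an ancient flow supported in $\bC$. By (B4) it equals $\theta(t)|\bC|$ for a.e.\ $t<0$, and $\theta\le1$ by Lemma \ref{entropy}. So (B5) applies at the images of $X_0$, and it gives the graph. The function $u$ is small in the scale-invariant $C^3$ norm. It solves a parabolic equation which also has the solution $0$, so Schauder estimates give the derivative bounds. The assertions at $t=t_0$ follow from (B1) and (B3).
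\end{proof}

\begin{lemma}\label{fine}
There is $A_0$ with the following property. Let the flow be $\eps_2$-admissible, let $N\ge N(r,I)$, and rescale so that $r$ becomes $1$. Then Lemma \ref{local} applies at every point $(z,-1)\in\cM$ with $z$ in
\[
\Omega:=\{\vr^{1+\beta}>A_0N\la z\ra^{2+\beta}\}.
\]
These points lie on the graph of a single function $u$ over a subset of $\bC$, and
\begin{equation}\label{finest}
|u|+\vr|\nabla u|+\vr^2|\nabla^2u|\le CN\vr^{-\beta}\la z\ra^{2+\beta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $(z_0,-1)$ be such a point. Since $\vr_0\le\la z_0\ra$, we have $r\la z_0\ra\le N\la z_0\ra<1/A_0$. On the large cylinder of Lemma \ref{local} we have $\|X\|\le3\la z_0\ra/\eps_2$. For large $A_0$ this cylinder lies in the region controlled by $N$, and there
\[
\dist(z,\bC)^{1+\beta}\le w(z)\le CN\la z_0\ra^{2+\beta}\le CA_0^{-1}\vr_0^{1+\beta}.
\]
So Lemma \ref{local} applies if $A_0$ is large. On its small cylinder, the bound for $w$ gives $|u|\le CN\vr_0^{-\beta}\la z_0\ra^{2+\beta}$, and \eqref{finest} follows. Two of the points in question with the same projection to $\bC$ lie in one such small ball, so they coincide.
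\end{proof}

\begin{proposition}\label{energy}
For every $\eps_2$-admissible flow, $r\in(0,1]$ and $O\in SO(k+1)$,
\[
0\le F(r)-\Theta_\bC\le CN(r,O)^2 .
\]
\end{proposition}

\begin{proof}
The first inequality follows from (A3). For the second, let $N:=N(r,I)$ and use the notation of Lemma \ref{fine}. The term $c_0r^2$ in $F(r)$ is at most $c_0N^2$.

Since $\bC$ is a minimal cone, the area element of the graph is at most $1+C(|\nabla u|^2+\vr^{-2}u^2)$, and $|z+u\nu|\ge|z|$. By \eqref{finest}, the contribution of $\Omega$ to $F(r)$ is at most
\[
\int_\bC\big(1+CN^2\vr^{-2\beta-2}\la z\ra^{4+2\beta}\big)\rho(z,-1)\,d\cH^k\le\Theta_\bC+CN^2.
\]
Here the integral converges because $2\beta+2<d$.

In the shell $R\le\la z\ra\le2R$, the complement of $\Omega$ is contained in $\{\vr\le s_R\}$, where $s_R^{1+\beta}=CNR^{2+\beta}$. By (A1) and a covering with balls, its mass is at most $CR^ms_R^d$. We multiply by the Gaussian weight and sum over dyadic $R$. The total is at most $CN^{d/(1+\beta)}$. This is at most $CN^2$, since $d>2+2\beta$ and $N\le1$.
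\end{proof}

\section{Blow-up argument}\label{s5}

Let $\alpha:=3/8$ in the resonant case, and $\alpha:=1/2$ otherwise.

\begin{proposition}\label{decay}
There are $L\ge4$, an integer $l\ge1$ and $\eps_3>0$ such that, with $K:=L^l$, we have $\eps_3\le\min\{\eps_2,1/K\}$ and the following holds. If a flow is $\eps_3$-admissible and $N(r,O)\le\eps_3$, then there is $O'\in SO(k+1)$ with
\[
\|O'-O\|\le KN(r,O),\qquad N(r/L,O')\le\tfrac12N(r,O)+K\big(F(Kr)-F(r/L)\big)^\alpha .
\]
\end{proposition}

The proof occupies the whole section. The number $L$ is fixed at the end, in terms of a constant $C_*$ which does not depend on it. Suppose that the proposition fails for this $L$. Then there is a sequence of counterexamples, with $O=I$, along which $K\to\infty$ and $\eps_3\to0$. We omit the index of the sequence and pass to subsequences freely. The symbol $o(\cdot)$ refers to this sequence. Put
\[
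r':=r/L,\qquad N:=N(r,I),\qquad N':=N(r',I),\qquad\delta:=F(Kr)-F(r').
\]
Since the choice $O'=I$ fails,
\begin{equation}\label{fail}
N\le2N',\qquad\delta^\alpha=o(N').
\end{equation}

\subsection{The linearized flow}
Rescale the flows so that $r'$ becomes $1$. Since $N\to0$, a limit is supported in $\bC$ for $t<-L^2$. By Lemma \ref{entropy} and (B4), it equals $|\bC|$ for all $t<0$. The quotient in \eqref{defN} for $N'$ therefore tends to $0$ on bounded regions. It is also at most $r'/\|X\|$ in the original scale. Hence $N'\to0$.

By (B5), the rescaled flows are graphs of functions $u\to0$ over an exhaustion of $\reg\bC\times(-\infty,0)$. By the definition of $N'$ and Schauder estimates, $u/N'$ converges smoothly on compact subsets of $\reg\bC\times(-\infty,-1]$ to a function $v$ with
\begin{equation}\label{vbound}
v_t=Jv,\qquad|v|+\vr|\nabla v|\le C\vr^{-\beta}\|X\|^{2+\beta}.
\end{equation}
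The normal component of $h+z^\perp/(2|t|)$, divided by $N'$, tends to $v_t+(v-z\cdot\nabla v)/(2|t|)$. This limit vanishes by \eqref{mono} and \eqref{fail}. Thus $v(z,t)=|t|^{1/2}U(z/|t|^{1/2})$, where
\[
\mathcal LU=0,\qquad\mathcal L:=J-\tfrac12z\cdot\nabla+\tfrac12 .
\]

\begin{lemma}\label{kernel}
We have $U=Bz\cdot\nu+U_0$, where $B$ is an antisymmetric matrix with $|B|\le C$, and $\mathcal LU_0=0$. Outside the resonant case, $U_0=0$. In the resonant case,
\[
U_0=\vr^{-2}P(y)+P_1(y),
\]
where $P$ and $P_1$ are odd polynomials of degree at most $3$ and $1$. If $P=0$, then $U_0=0$.
\end{lemma}

\begin{proof}
Expand $U$ in eigenfunctions of $\Sigma$ and in Hermite polynomials in $y$, for the weight $e^{-|y|^2/4}$. The coefficient $f(\vr)$ which corresponds to an eigenvalue $\mu$ and a Hermite polynomial of degree $n$ solves
\[
f''+\frac{d-1}\vr f'-\frac\mu{\vr^2}f-\frac\vr2f'+\frac{1-n}2f=0 .
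\]
By \eqref{vbound}, $f=O(\vr^{-\beta})$ near $0$, and $f$ grows at most polynomially. Since $\gamma^-<-\beta$, the first condition shows that $f$ is a multiple of
\[
\vr^{\gamma^+}\,{}_1F_1\Big(\frac{\gamma^++n-1}2;\ \gamma^++\frac d2;\ \frac{\vr^2}4\Big),
\]
where ${}_1F_1$ is Kummer's function. This has polynomial growth only if $\gamma^++n+2j=1$ for an integer $j\ge0$, and then ${}_1F_1$ is a polynomial of degree $j$.

By the list in Section \ref{s:cones}, the possibilities are as follows. The cases $(\gamma^+,n,j)=(1,0,0)$ and $(0,1,0)$ give the fields $Bz\cdot\nu$. The cases $(-2,3,0)$ and $(-2,1,1)$ occur only in the resonant case, and they give $U_0$. The last assertion holds because ${}_1F_1=1$ at $\vr=0$.
\end{proof}

\subsection{The flux across a thin tube}

\begin{lemma}\label{flux}
In the resonant case, $P=0$.
\end{lemma}

\begin{proof}
Here $d=7$ and $\beta=2$. Put $\lambda:=(N')^{1/3}$. Since $\alpha=3/8$, \eqref{fail} gives $\delta^{1/2}=o(\lambda^4)$.

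\smallskip
\emph{Step 1: a good time slice.} By \eqref{mono} we can choose $t\in[-2,-1]$ with $\|V_t\|=\|V_{t-}\|$ at which the spatial integral in \eqref{mono} is at most $C\delta$. A parabolic dilation by a bounded factor does not change $v$, so we may assume that $t=-1$. We work at this time.

Fix a large constant $A_1$. For $A>A_1$ let
\[
D:=\big\{z\in\bC:\ \vr\ge\lambda\max\{A,\,A_1\la y\ra^{4/3}\},\ |z|\le1/\lambda\big\},\qquad Y:=\{y:A_1\la y\ra^{4/3}<A\}.
\]
If $A_1$ is large and $\lambda$ is small, a conical neighborhood of $D$ within $\{|z|\le2/\lambda\}$ lies in the set $\Omega$ of Lemma \ref{fine}. The set of points of $D$ over which $\spt\|V_{-1}\|$ has a point is closed and non-empty. It is also open, by Lemma \ref{local} and $\|V_{-1}\|=\|V_{-1-}\|$. As $D$ is connected, $u$ is defined on all of $D$, and \eqref{finest} gives
\begin{equation}\label{ub}
|u|+\vr|\nabla u|+\vr^2|\nabla^2u|\le C\lambda^3\vr^{-2}\la z\ra^4 .
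\end{equation}
Let $\Phi$ be the normal component of $h+z^\perp/2$ on the graph. Then
\begin{equation}\label{eq}
\mathcal Lu=\Phi+Q,\qquad|Q|\le C\lambda^6\vr^{-7}\la z\ra^{10},
\end{equation}
because $Q$ consists of terms at least quadratic in $u$. The Gaussian $L^2$ norm of $\Phi$ on the graph is $o(\lambda^4)$.

Let $\bar u(\vr,y)$ be the average of $u$ over $\Sigma$, and set
\[
G:=\lambda^{-3}\vr^2\bar u,\qquad\mathcal F:=\lambda^{-1}\vr^2\partial_\vr G,\qquad\mathcal F_A(y):=\mathcal F(A\lambda,y)\quad(y\in Y).
\]
By \eqref{ub}, $|\mathcal F_A|\le CA\la y\ra^4$. Below, constants $C$ do not depend on $A$, and $e(A)$ denotes quantities which tend to $0$ as $A\to\infty$.

\smallskip
\emph{Step 2: the total flux vanishes.} We claim that
\begin{equation}\label{green}
\limsup\Big|\int_Y\mathcal F_A\,P\,e^{-|y|^2/4}\,dy\Big|\le e(A).
\end{equation}
The operator $\mathcal L$ is symmetric for the weight $e^{-|z|^2/4}$, and $\mathcal LU_0=0$. So Green's identity gives
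\[
\int_DU_0(\Phi+Q)\,e^{-|z|^2/4}=\int_{\partial D}(U_0\,\partial_nu-u\,\partial_nU_0)\,e^{-|z|^2/4},
\]
where $n$ is the outer conormal. We estimate each term.

We have $|U_0|\le C\vr^{-2}\la z\ra^4$, and the volume element of $\bC$ is $\vr^6\,d\vr\,dy$ times that of $\Sigma$. The term with $\Phi$ is $o(\lambda^4)$ by the Cauchy--Schwarz inequality. Here we use $|u|\le|z|/10$ to compare the Gaussian weights on $\bC$ and on the graph. The term with $Q$ is at most $C\lambda^6\int_{A\lambda}^\infty\vr^{-3}d\vr=C\lambda^4A^{-2}$.

The part of $\partial D$ with $|z|=1/\lambda$ contributes $o(\lambda^4)$. By \eqref{ub}, the part with $\vr=\lambda A_1\la y\ra^{4/3}$ contributes at most
\[
C\lambda^4\int_{\R^m\setminus Y}\la y\ra^{10}e^{-|y|^2/4}\,dy=\lambda^4e(A).
\]
On the remaining part, $\vr=A\lambda$ and $y\in Y$. There
\[
\vr^6(U_0\,\partial_\vr\bar u-\bar u\,\partial_\vr U_0)=P\,\vr^2\partial_\vr(\vr^2\bar u)+\vr^6P_1\partial_\vr\bar u=\lambda^4P\mathcal F_A+o(\lambda^4).
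\]
Dividing by $\lambda^4$ gives \eqref{green}.

\smallskip
\emph{Step 3: the flux in terms of the height.} Let $\psi\in C_c^\infty(Y)$ be non-negative, and put $[\psi]:=\int\psi\la y\ra^{10}dy$. Averaging \eqref{eq} over $\Sigma$ gives
\[
\lambda^4\partial_\vr\mathcal F=\vr^4\Big(\bar\Phi+\bar Q-\Delta_y\bar u+\tfrac12\vr\,\partial_\vr\bar u+\tfrac12y\cdot\nabla_y\bar u-\tfrac12\bar u\Big).
\]
We multiply by $\psi$, integrate by parts in $y$, and integrate from $A\lambda$ to $\vr\le1$. By \eqref{ub} and \eqref{eq},
\[
\Big|\int\big(\mathcal F(\vr,\cdot)-\mathcal F_A\big)\psi\,dy\Big|\le o(1)+CA^{-2}[\psi]+C_\psi\lambda^{-1}\vr^3 .
\]
Now multiply by $\lambda\vr^{-2}$ and integrate from $A\lambda$ to a fixed $s\le1$. This gives
\[
\Big|\int\big(G(s,\cdot)-G(A\lambda,\cdot)-A^{-1}\mathcal F_A\big)\psi\,dy\Big|\le o(1)+CA^{-3}[\psi]+C_\psi s^2 .
\]
The field $Bz\cdot\nu$ has average zero over $\Sigma$, so $G(s,\cdot)\to P+s^2P_1$. Passing to the limit and then letting $s\to0$, we obtain
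\begin{equation}\label{height}
\limsup\Big|\int\Big(\mathcal F_A-A\big(P-G(A\lambda,\cdot)\big)\Big)\psi\,dy\Big|\le CA^{-2}[\psi].
\end{equation}

\smallskip
\emph{Step 4: comparison with the leaves.} The function $\vr^2v$ extends continuously to $\vr=0$, and its value there at $t=-1$ is $P(y)$. Fix $y_0$ with $P(y_0)>0$. We apply Proposition \ref{tube}, after scaling, on
\[
\{\vr\le s,\ |y-y_0|\le\tau\}\times[-1-\tau^2,-1].
\]
We may take $M=M_0=C\la y_0\ra^4\lambda^3$. On $\{\vr=s\}$, the quotient $\Lambda_+/\lambda^3$ converges to the positive part of $\vr^2v$. We pass to the limit along the sequence, and then let $s\to0$, $\tau\to0$ and $\kappa\to0$, in this order. It follows that
\[
\Lambda_+\le\lambda^3(P(y)+o(1))
\]
at the points of the graph over $\{\vr=A\lambda\}$. This holds uniformly for $y$ in compact subsets of $Y\cap\{P>0\}$.

These points therefore lie below the leaf $\lambda(P+o(1))^{1/3}S_+$. By Lemma \ref{sign}, the leaf $\sigma S_+$ is the graph of $\sigma^3\vr^{-2}+b_+\sigma^4\vr^{-3}+O(\sigma^6\vr^{-5})$ where $\vr/\sigma$ is large. This applies here, since $|P|\le C\la y\ra^4$ and $A_1$ is large. Hence
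\[
G(A\lambda,y)\le P+b_+P^{4/3}A^{-1}+CP^2A^{-3}+o(1).
\]
If $\psi$ is supported in $Y\cap\{P>0\}$, then \eqref{height} gives
\[
\liminf\int\mathcal F_A\psi\,dy\ge-b_+\int P^{4/3}\psi\,dy-CA^{-2}[\psi].
\]
If $\psi$ is supported in $Y\cap\{P<0\}$, the same argument with $\Lambda_-$ gives
\[
\liminf\int(-\mathcal F_A)\psi\,dy\ge-b_-\int|P|^{4/3}\psi\,dy-CA^{-2}[\psi].
\]

For fixed $A$, the functions $\mathcal F_A$ are uniformly bounded on $Y$. So these inequalities extend by approximation in $L^1$ to $\psi=|P|e^{-|y|^2/4}$ on the two sets. We add them and use that $P$ is odd:
\[
\liminf\int_Y\mathcal F_AP\,e^{-|y|^2/4}\,dy\ge-\frac{b_++b_-}2\int_Y|P|^{7/3}e^{-|y|^2/4}\,dy-CA^{-2}.
\]
Compare this with \eqref{green} and let $A\to\infty$. Since $b_++b_-<0$, we conclude that $P=0$.
\end{proof}

\subsection{Decay of the height}
We now have $v=Bz\cdot\nu$ in all cases. Set $O':=\exp(N'B)$, where we take $B=0$ if $v=0$. On compact subsets of $\{\vr>0,\ t\le-1\}$, the rescaled flows are within distance $o(N')$ of $O'\bC$. Also $N(r',O')\le CN'$. We claim that
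\begin{equation}\label{claim}
N(r',O')\le C_*L^{-1}N+o(N'),
\end{equation}
where $C_*\ge1$ does not depend on $L$.

We return to the original scale. Since $r'\le N/L$, it suffices to estimate the quotient in \eqref{defN} along an arbitrary sequence of points $X=(z,t)\in\cM$ with $t\le-r'^2$ and $R:=\|X\|\le1$.

\smallskip
\emph{Case 1: $R/r'$ is bounded.} Rescale so that $r'=1$, and rotate by $O'^{-1}$. If $\vr(z)$ is bounded away from $0$, the quotient is $o(N')$. Otherwise, fix $s$ and apply Proposition \ref{tube} to $\Lambda_\pm$ on $[t-1,t]$. We may take $M=M_0=O(N')$ and $M_1=o(N')$. The quotient is then at most $o(N')+O(N')e^{-c/s}$. Since $s$ is arbitrary, it is $o(N')$.

\smallskip
In the remaining cases $R/r'\to\infty$. Replacing $O'$ by $I$ then changes the quotient by $o(N')$. So we estimate $W:=r'w(z)/R^{2+\beta}$.

\smallskip
\emph{Case 2: $t\le-r^2$ or $R\ge1/2$.} In the first situation, $W\le N/L$ by the definition of $N$. In the second, $W\le2r'\le2N/L$.

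\smallskip
From now on $t>-r^2$, and so $R=|z|$.

\smallskip
\emph{Case 3: $r'(N')^{-2/3}\le R<1/2$.} By (B3) there is $(z',-r^2)\in\cM$ with $|z-z'|\le Cr$. By \eqref{wprop},
\[
W\le2N/L+Cr'r/R^2\le2N/L+CL(N')^{4/3}=2N/L+o(N').
\]

\emph{Case 4: $R<r'(N')^{-2/3}$.} Since $N'\ge r'$, we have $R\to0$. Rescale so that $R$ becomes $1$. The time $-r^2$ becomes $t_0:=-r^2/R^2$, which tends to $0$. Put
\[
M':=N'R/r',\qquad M'':=NR/r .
\]
Then $M'\le(N')^{1/3}\to0$. On $\cM$ we have $w\le M'\|\cdot\|^{2+\beta}$ up to the time of $X$, and $w\le M''\|\cdot\|^{2+\beta}$ at time $t_0$.

Fix $s\in(0,1)$. Lemma \ref{local} applies at all points of $\cM$ in $B_4$ with $\vr\ge s$ and with time between $t_0$ and that of $X$. It gives $|u_t|\le C_sM'$ on backward cylinders which contain the time $t_0$. Following the graph back to that time, we find that at these points
\[
w\le CM''+C_sM'|t_0|=CM''+o(M').
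\]
If $\vr(z)<s$, we use this bound as $M_1$ in Proposition \ref{tube}, with $M_0=CM''$ and $M=CM'$. In either situation,
\[
w(z)\le CM''+CM'e^{-c/s}+o(M'),
\]
where $C$ is independent of $s$ and $L$. In the original scale this reads $W\le CN/L+CN'e^{-c/s}+o(N')$. Since $s$ is arbitrary, \eqref{claim} is proved.

\smallskip
Now fix $L:=4C_*$. If $N/N'\to0$, then $v$ vanishes for $t\le-L^2$, and so $v=0$ and $O'=I$. Then \eqref{claim} reads $N'=o(N')$, which is impossible. Hence $N/N'$ is bounded away from $0$ along a subsequence. Far along this subsequence we have $\|O'-I\|\le CN'\le KN$, and $N(r',O')\le N/2$ by \eqref{claim}. This contradicts the choice of the counterexamples, and Proposition \ref{decay} is proved. \qed

\section{Proof of the main result}\label{s6}

\begin{proof}[Proof of Theorem \ref{main2}]
We use a discrete form of the summation argument of Simon \cite{Simon83}. Let $r_0\le1/K$ be small. For $i\ge-l$ set
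\[
r_i:=L^{-i}r_0,\qquad f_i:=F(r_i)-\Theta_\bC .
\]
The sequence $f_i$ is non-negative and non-increasing. Put $O_0:=I$. As long as $N_i:=N(r_i,O_i)\le\eps_3$, Proposition \ref{decay} provides $O_{i+1}$ with
\[
\|O_{i+1}-O_i\|\le KN_i,\qquad N_{i+1}\le\tfrac12N_i+K(f_{i-l}-f_{i+1})^\alpha .
\]
For $-l\le i<0$ set $N_i:=f_i^{1/2}$. By Proposition \ref{energy}, $f_i\le CN_i^2$ for all $i$ under consideration. By Lemma \ref{entropy} and (A4), the numbers $N_{-l},\dots,N_0$ are as small as we wish if we choose first $r_0$ and then $\eps_1$ small.

Let $\theta:=1-(1-\alpha)/(2\alpha)$. Thus $\theta=1/6$ in the resonant case and $\theta=1/2$ otherwise. For $0\le f'\le f$ with $f>0$, and for $\kappa>0$, Young's inequality and concavity give
\[
(f-f')^\alpha\le\kappa f^{1/2}+C_\kappa(f-f')f^{\theta-1}\le\kappa f^{1/2}+C_\kappa'(f^\theta-f'^\theta).
\]
With a suitable $\kappa$ we obtain
\[
N_{i+1}\le\tfrac12N_i+\tfrac14N_{i-l}+C(f_{i-l}^\theta-f_{i+1}^\theta).
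\]
Let $0\le n\le n'$, and suppose that $N_{n'}$ is defined. Summing over $n\le i<n'$ gives
\begin{equation}\label{sum}
\sum_{i=n}^{n'}N_i\le C\Big(\sum_{i=n-l}^nN_i+f_{n-l}^\theta\Big)\le C\Big(\sum_{i=n-l}^nN_i\Big)^{2\theta}.
\end{equation}
For $n=0$, the right-hand side is less than $\eps_3$ by our choice of $r_0$ and $\eps_1$. Hence the construction continues for all $i$, and the tails $T_n:=\sum_{i\ge n}N_i$ are finite.

By \eqref{sum} we have $T_n\le C(T_n-T_{n+l+1})^{2\theta}$. If $2\theta=1$, then $T_n$ decays geometrically. If $2\theta=1/3$, then $T_n\le Cn^{-1/2}$. In both cases $T_n\le C\omega_{a'}(r_n)$ for some $a'>0$. The rotations $O_i$ converge to a rotation $O$, and
\begin{equation}\label{final}
N(r_i,O)\le N_i+C\|O-O_i\|\le CT_i\le C\omega_{a'}(r_i).
\end{equation}

It is enough to prove \eqref{rate} for small $r$. Put $\kappa:=\omega_{a'}(r)^{1/2}$, and choose $i$ with $r_i\le\kappa r<Lr_i$. Let $(z,t)\in\cM$ with $\|(z,t)\|\le r$. By (B3) there is $(z',t')\in\cM$ with $t'=\min\{t,-r_i^2\}$ and $|z-z'|\le C\kappa r$. By \eqref{wprop} and \eqref{final},
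\[
\dist(z',O\bC)^{1+\beta}\le C\omega_{a'}(r)\,r^{2+\beta}/r_i\le C\kappa r^{1+\beta}.
\]
This proves \eqref{rate} with $a:=a'/(2+2\beta)$.

By \eqref{rate}, every tangent flow at $(0,0)$ is supported in $O\bC$ for $t<0$. By (B4) and self-similarity, it is an integer multiple of $|O\bC|$ there. Since $\Theta_\bC\le\Theta(0,0)\le F(r_0)<2\Theta_\bC$, the multiplicity is one, and $\Theta(0,0)=\Theta_\bC$.
\end{proof}

\appendix
\section{The second coefficient of the leaves}\label{app}

\begin{proof}[Proof of Lemma \ref{sign}]
The functions $u_\pm$ satisfy $u''+6u'/\vr+6u/\vr^2=O(\vr^{-7})$. Variation of constants gives the expansion, which may be differentiated.

After possibly exchanging $p$ and $q$, the profile curve of a leaf is
\[
(|x'|,|x''|)=e^s(\cos\vartheta,\sin\vartheta),\qquad0\le\vartheta<\vartheta_0:=\arctan\sqrt{q/p},
\]
where $s=s(\vartheta)$. So there are three leaves to consider, with $(p,q)=(3,3)$, $(4,2)$ and $(2,4)$. Write $b_{p,q}$ for their second coefficients. We must show that $b_{3,3}<0$ and $b_{4,2}+b_{2,4}<0$.

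The area element is a constant times $e^{7s}\cos^p\vartheta\sin^q\vartheta\,(ds^2+d\vartheta^2)^{1/2}$. With $v:=d\vartheta/ds$ and $\xi:=(q\cot\vartheta-p\tan\vartheta)/4$, the Euler--Lagrange equation is
\[
dv/ds=(1+v^2)(4\xi-7v).
\]
If $v=\cot\phi$, this reads $d\phi/d\vartheta=7-4\xi\tan\phi$, with $\phi(0)=0$. Hence $\phi'(0)=7/(q+1)$, and $0<v<\infty$ for $\vartheta>0$.

We regard $\eta:=v/\xi$ as a function of $\xi\in(0,\infty)$. It satisfies
\begin{equation}\label{ode}
\xi\eta'=\frac{(1+\xi^2\eta^2)(7\eta-4)}{\eta D}-\eta,\qquad\eta(\infty)=\frac{4(q+1)}{7q},
\end{equation}
where $D:=-d\xi/d\vartheta$ is given by
\[
D=3+\tfrac43\xi^2\quad(q=3),\qquad D=3+\tfrac32\xi^2\pm\tfrac12\xi\sqrt{\xi^2+2}\quad(+\text{ for }q=2,\ -\text{ for }q=4).
\]
For a solution of the differential equation with $\eta<4/3$, put
\[
I(\eta):=(\eta-1)(4-3\eta)^{-4/3},\qquad W(\eta):=(7\eta-4)(4-3\eta)^{-7/3},\qquad H:=\xi^{-1/3}I(\eta).
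\]
Both $I$ and $W$ are increasing on $(4/7,4/3)$. A direct computation gives
\begin{equation}\label{Hprime}
H'=\xi^{-4/3}\,W(\eta)\,\frac{3+3\xi^2\eta^2-D}{3D}.
\end{equation}
For a leaf with coefficient $b$ we have $\vartheta_0-\vartheta=e^{-3s}+be^{-4s}+O(e^{-6s})$. Therefore $\xi=3(\vartheta_0-\vartheta)+O(e^{-6s})$ and $v=\xi+be^{-4s}+O(e^{-6s})$, and
\[
H(0+)=3^{-4/3}b .
\]
In what follows, solutions are followed in the direction of decreasing $\xi$.

\smallskip
\emph{The case $q=3$.} We have $\eta(\infty)=16/21$, and $\eta'<0$ whenever $\eta=2/3$. So $\eta>2/3$ everywhere. By \eqref{Hprime}, $H'>0$ as long as $\eta<4/3$. Since $H(\infty)=0$, we get $H<0$ and $\eta<1$ everywhere, and $H(0+)<0$. Thus $b_{3,3}<0$.

\smallskip
\emph{The case $q=2$.} We first show that $v<\ell:=(60\xi+1)/64$. This holds for large $\xi$, because $\eta(\infty)=6/7$. It suffices to check that $dv/d\xi>15/16$ whenever $v=\ell$, that is,
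\[
(1+\ell^2)(7\ell-4\xi)>\tfrac{15}{16}\,\ell D .
\]
Since $\xi\sqrt{\xi^2+2}\le\frac53\xi^2+\frac13$, we have $D\le(19+14\xi^2)/6$. So $64$ times the difference of the two sides is at least
\[
(1+\ell^2)(164\xi+7)-\tfrac5{32}(60\xi+1)(19+14\xi^2)\ge12\xi^3+8\xi^2-14\xi+4 .
\]
This is positive, because $8\xi^2+2\ge8\xi$ and $12\xi^3+2>6\xi$. In particular, $\eta\le1$ for $\xi\ge1/4$.

Suppose now that $\xi\le1/4$ and $1\le\eta\le1.04$. Then $W\le4.5$, $D\ge3$ and $D-3-3\xi^2\eta^2\le0.72\xi-1.5\xi^2$. By \eqref{Hprime},
\[
-H'\le\xi^{-1/3}(0.36-0.75\xi).
\]
The right-hand side is positive, and $H\le0$ where $\eta\le1$. Integrating, we find that as long as $\eta\le1.04$,
\[
H(\xi)\le0.4275\,(4^{-2/3}-\xi^{2/3}).
\]
This gives $I(\eta)=\xi^{1/3}H<0.042<I(1.04)$. So $\eta$ never reaches $1.04$, and
\[
H(0+)\le0.4275\cdot4^{-2/3}<0.17 .
\]

\emph{The case $q=4$.} Here $\eta(\infty)=5/7$ and $D\le3+1.5\xi^2-0.7\xi$. At $\eta=0.85$, the right-hand side of \eqref{ode} is positive provided that $0.325\xi^2+0.505\xi>0.2175$. This holds for $\xi\ge0.36$. Hence $\eta(0.36)\le0.85$. So $\eta\le\tilde\eta$ on $(0,0.36]$, where $\tilde\eta$ is the solution with $\tilde\eta(0.36)=0.85$. Let $\tilde H$ be the corresponding function $H$.

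For $\xi\le0.36$ we have $3+1.5\xi^2-0.73\xi\le D\le3$. At $\eta=0.84$, the right-hand side of \eqref{ode} is negative provided that $0.27\xi^2+0.52\xi<0.2368$. This holds for $\xi\le0.36$. Hence $\tilde\eta\ge0.84$ and $W(\tilde\eta)\ge0.75$. By \eqref{Hprime},
\[
\tilde H'\ge0.75\cdot\tfrac{0.7}9\,\xi^{-1/3}.
\]
In particular, $\tilde H$ remains negative, so $\tilde\eta<1$ and $\tilde\eta$ exists on $(0,0.36]$. Since $\tilde H(0.36)<-0.128$,
\[
H(0+)\le\tilde H(0+)<-0.128-0.0875\cdot(0.36)^{2/3}<-0.172 .
\]

The last two cases give $3^{-4/3}(b_{4,2}+b_{2,4})<0.17-0.172<0$.
\end{proof}

\end{document}
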